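\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\newtheorem{defi}{Definition}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{rem}{Remark}[section]

\newcommand\g{\mathfrak g}
\newcommand\go{\mathfrak g^{\bar 0}}
\newcommand\gu{\mathfrak g^{\bar 1}}
\newcommand\bo{\mathfrak b^{\bar 0}}
\newcommand\Go{G^{\bar 0}}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\fl{\mathfrak l}
\newcommand\fm{\mathfrak m}
\newcommand\fn{\mathfrak n}
\newcommand\fq{\mathfrak q}
\newcommand\fu{\mathfrak u}
\newcommand\C{\mathbb C}
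\newcommand\Z{\mathbb Z}
\newcommand\F{\mathbb F}
\newcommand\OO{\mathbb O}
\newcommand\cO{\mathcal O}
\newcommand\cK{\mathcal K}
\newcommand\cG{\mathcal G}
\newcommand\cX{\mathcal X}
\newcommand\hv{h^\vee}
\newcommand\tv{\theta^\vee}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}
\title[Arbitrary abelian subalgebras]{On the structure of arbitrary abelian subalgebras in graded Lie algebras, and a linear bound for commuting matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a graded simple Lie algebra with dual Coxeter number $\hv$. We prove that every abelian subalgebra of the degree one part has a subspace of codimension less than $\hv$ which is conjugate into a Borel stable abelian subalgebra. The statement can be integrated: every variation of Hodge structure is swept out, in codimension less than $\hv$, by pieces of horizontal Schubert cells. By the same method we show that $d$ commuting $n\times n$ matrices generate an algebra of dimension at most $2^{d-1}n$. This determines the order of growth in Gerstenhaber's problem for any number of matrices.
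\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\g$ be a complex simple Lie algebra with dual Coxeter number $\hv$, and let $\sigma$ be a semisimple automorphism of $\g$. Write $\go$ for its fixed point subalgebra and $\gu$ for one of its eigenspaces. Let $\bo$ be a Borel subalgebra of $\go$, and let $\Go$ be the connected group of inner automorphisms of $\g$ with Lie algebra $\go$. The main examples are $\gu=\g$ and the infinitesimal symmetric spaces $\g=\go\oplus\gu$. The question studied in this paper is the following: {\it how far can an abelian subalgebra of $\gu$ be from the conjugates of the $\bo$-stable ones?}

Much is known about the stable ones. The main steps were these.
\begin{itemize}
\item[1905:] Schur \cite{Schur} found the largest dimension of an abelian subalgebra of $gl_n$. It is reached by adding the scalars to a block $\Hom(\C^n/U,U)$.
\item[1945:] Malcev \cite{Mal} solved the same problem for every simple $\g$.
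\item[1965:] Kostant \cite{Ko} showed that the abelian ideals of a Borel subalgebra index the components of the submodule of $\Lambda\g$ spanned by all abelian subalgebras. Panyushev \cite{Pan} later extended this to symmetric spaces.
\item[2004:] Suter \cite{Suter} wrote the dimension of each maximal abelian ideal as $\hv-1$ plus a difference of two numbers of roots. Cellini, M\"oseneder Frajria and Papi \cite{CMP} encoded the $\bo$-stable abelian subalgebras of a symmetric space in an affine Weyl group.
\item[2011:] Cellini, M\"oseneder Frajria, Papi and Pasquali \cite{CMPP} listed the maximal $\bo$-stable abelian subalgebras of every symmetric space and computed their dimensions.
\end{itemize}
These results reach an arbitrary abelian subalgebra $\fa$ through Borel's fixed point theorem, which degenerates $\fa$ to a stable one. The degeneration preserves the dimension, but it says little about $\fa$ itself. Nor can one hope to list all $\fa$, since already the classification of pairs of commuting matrices is wild \cite{GP}. Our first result says that everything which is not accounted for by the stable subalgebras is confined to $\hv-1$ dimensions.

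\begin{thA}
For every abelian subalgebra $\fa\subseteq\gu$ there are a $\bo$-stable abelian subalgebra $\fm\subseteq\gu$ and an element $k\in\Go$ such that
$$\dim\fa-\dim(\fa\cap k\fm)\le\hv-1.$$
\end{thA}

No assumption of maximality or of large dimension is made on $\fa$. For a symmetric space, $\fm$ can be taken from the finite list of \cite{CMPP}. In a classical Lie algebra the dimension of $\fa$ can be quadratic in the rank, whereas $\hv$ is linear. For $\gu=\g$ the constant is optimal in types $A$ and $C$, and asymptotically optimal in types $B$ and $D$ (Proposition \ref{sharp}).

Abelian subalgebras of $\gu$ are the tangent spaces to the integral manifolds of an invariant distribution on a flag variety $\cX$, which we recall in Section \ref{horizontal}. These manifolds are called horizontal. For a symmetric space, $\cX$ is an affine flag variety. For a $\Z$-grading, $\cX$ is a variety $G/P$ and the horizontal manifolds are those which satisfy Griffiths transversality, that is, the local variations of Hodge structure. The $\bo$-stable abelian subalgebras correspond to horizontal Schubert cells. Robles \cite{Ro}, following \cite{Ca,CKT}, proved that the horizontal Schubert varieties of $G/P$ attain the largest possible dimension. We show that every horizontal manifold of large dimension is built out of them.

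\begin{thB}
Through a general point of a horizontal submanifold $Z\subseteq\cX$ there passes a submanifold of $Z$ which has codimension at most $\hv-1$ and lies in a translate of a horizontal Schubert cell.
\end{thB}

Our third result concerns Schur's problem with a bounded number of generators. Gerstenhaber \cite{Ge} proved in 1961 that two commuting $n\times n$ matrices generate a unital algebra of dimension at most $n$ (see also \cite{MT}). This is false for four matrices, and for three it is a long-standing problem; see \cite{Gu,HO,RS}. The possible size of the excess over $n$ is discussed by Bergman \cite{Berg}. As far as we know, no bound linear in $n$ was available for any $d\ge3$.

\begin{thC}
Let $A$ be the unital algebra generated by $d\ge1$ commuting $n\times n$ matrices over a field $\F$. Then
$$\dim A\le2^{d-1}n.$$
If $\F$ is algebraically closed, there is even a vector $v\in\F^n$ with $\dim A\le 2^{d-1}\dim Av$. In this last inequality the constant $2^{d-1}$ is optimal for every $d$.
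\end{thC}

The best constant in front of $n$ also grows exponentially with $d$ (Corollary \ref{growth}). We do not determine it. In particular, for three matrices we obtain $4n$, and we do not decide whether $n$ is a bound.

The proofs go as follows.
\begin{itemize}
\item We show that an abelian inner ideal of $\g$ meets $\gu$ in a Borel stable subalgebra (Proposition \ref{graded}).
\item We let $\fa$ act on the minimal nilpotent orbit. Its orbits are isotropic, so a generic stabilizer has codimension at most $\hv-1$. We prove that this stabilizer lies in an abelian inner ideal (Theorem \ref{inner}).
\item We replace points of the minimal orbit by formal arcs. The stabilizers can then be integrated (Lemma \ref{leaf}), and the resulting leaves lie in Schubert cells (Theorem \ref{cells}).
\item We apply the generic stabilizer argument to the images of the powers of one of the matrices, and count standard monomials (Theorem \ref{matrices}).
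\end{itemize}
None of these steps uses the classification of simple Lie algebras.

Two of the tools are known. Lemma \ref{DV} is the argument of Duflo and Vergne \cite{DV}, often called Vinberg's lemma. In linear algebra it goes back to Flanders \cite{Fl} and Amitsur \cite{Am}, and arguments of a similar kind have been used to bound the dimension of abelian spaces of matrices; compare \cite{Ca}. Inner ideals are studied in \cite{Be}, and for abelian ones Lemma \ref{parabolic} also follows from \cite{FGGN}. We include proofs of both lemmas.

\section{Setup}
\subsection{Gradings}\label{gradings}
Let $G$ be the adjoint group of $\g$. We write $kx$ for the adjoint action. Let $(\cdot,\cdot)$ be the Killing form, and let $\perp$ refer to it. Fix a semisimple automorphism $\sigma$ and a number $\zeta\in\C^*$, and set
$$\go=\{x\in\g\mid\sigma x=x\},\qquad\gu=\{x\in\g\mid\sigma x=\zeta x\}.$$
The connected subgroup $\Go\subseteq G$ with Lie algebra $\go$ is reductive. We have three cases especially in mind.
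\begin{enumerate}
\item {\it The adjoint case}: $\sigma=\mathrm{Id}$ and $\zeta=1$. The $\bo$-stable abelian subalgebras are the abelian ideals of a Borel subalgebra. This case is equivalent to that of the symmetric space given by the flip of $\g\oplus\g$.
\item {\it The symmetric case}: $\sigma$ is an involution and $\zeta=-1$.
\item {\it The $\Z$-graded case}: $\g=\bigoplus_{j\in\Z}\g_j$, the number $\zeta$ is not a root of unity, and $\sigma$ acts on $\g_j$ by $\zeta^j$. Then $\go=\g_0$ and $\gu=\g_1$.
\end{enumerate}
Cases (1) and (2) together make up the setting of \cite{CMPP}.

\subsection{The minimal nilpotent orbit}\label{minimal}
Choose a Cartan subalgebra and a Borel subalgebra $\fb$ of $\g$ containing it. They need not be related to $\sigma$. Let $B\subset G$ be the corresponding Borel subgroup and $\theta$ the highest root. Let $e,\tv,f$ be an $sl_2$-triple with $e$ and $f$ root vectors for $\theta$ and $-\theta$. The eigenspaces of $\ad\tv$ give a grading
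$$\g=\g(-2)\oplus\g(-1)\oplus\g(0)\oplus\g(1)\oplus\g(2),\qquad\g(2)=\C e,\quad\g(-2)=\C f.$$
Let $L\subset G$ be the stabilizer of $f$ and $\tv$. It also fixes $e$, so it is reductive. Its Lie algebra $\fl$ is the centralizer of $e$ and $f$, and $\g(0)=\fl\oplus\C\tv$. We set
$$V=\g(-1),\qquad\fn=\g(-1)\oplus\g(-2),\qquad T=[\g,f]=\C\tv\oplus\fn.$$
The map $\ad e$ is an isomorphism of $\fl$-modules from $V$ to $\g(1)$. The kernel of the action of $\fl$ on $V$ is therefore a proper ideal of $\g$. Hence {\it $\fl$ acts faithfully on $V$}.

Let $\OO=Gf$ be the minimal nilpotent orbit. It spans $\g$, its closure is $\OO\cup\{0\}$, and $\dim\OO=2\hv-2$ by \cite{Wang}. Its tangent space at $f$ is $T=[\fb,f]$, so $Bf$ is open and dense in $\OO$.

\begin{lemma}\label{isotropic}
If $\fa\subseteq\g$ is abelian and $x\in\OO$, then $\dim[\fa,x]\le\hv-1$.
\end{lemma}
\begin{proof}
The formula $\langle[y,x],[y',x]\rangle=(x,[y,y'])$ defines a symplectic form on $[\g,x]=T_x\OO$, and $[\fa,x]$ is isotropic for it.
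\end{proof}

\subsection{Generic stabilizers}
In this subsection the ground field is any algebraically closed field. Let $E$ be a finite dimensional vector space, $\fa\subseteq\End(E)$ a subspace, and $X\subseteq E$ a smooth irreducible locally closed subvariety. For $x\in X$ set $\fa_x=\{y\in\fa\mid yx=0\}$. We call $x$ {\it generic} if $\dim\fa x$ takes its largest value on $X$. The generic points form a dense open subset of $X$.

\begin{lemma}\label{DV}
If $x$ is generic, then $\fa_x(T_xX)\subseteq\fa x$. If moreover the elements of $\fa$ commute, then $y'y(T_xX)=0$ for all $y,y'\in\fa_x$.
\end{lemma}
\begin{proof}
Over the set of generic points the spaces $\fa_x$ are the kernels of a bundle map of constant rank, so they form a vector bundle. Hence any $y\in\fa_x$ is the value at $x$ of a regular $\fa$-valued function $\tilde y$, defined near $x$, with $\tilde y(x')x'=0$ for all $x'$. Differentiating along $\xi\in T_xX$ gives
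$$y\xi=-(\partial_\xi\tilde y)x\in\fa x.$$
If $\fa$ is commutative and $y'\in\fa_x$, then $y'\fa x=\fa y'x=0$.
\end{proof}

\section{Inner ideals and Borel stable abelian subalgebras}
In this section we construct the stable subalgebras which occur in Theorems A and B.

\begin{defi}
A subspace $I\subseteq\g$ is an inner ideal if $[I,[I,\g]]\subseteq I$.
\end{defi}

Intersections of inner ideals are inner ideals. If $I$ is an abelian inner ideal, then $(\ad y)^3=0$ for all $y\in I$.

\begin{lemma}\label{IU}
For every subspace $U\subseteq V$, the space
$$I(U)=\{y\in\fl\mid[y,V]\subseteq U,\ [y,U]=0\}$$
is an abelian inner ideal of $\g$.
\end{lemma}
\begin{proof}
For $y\in\fl$ let $\bar y$ be the operator induced on $V$. Let $y,y'\in I(U)$. Then $\bar y\bar y'=\bar y'\bar y=0$, so $[y,y']=0$ by faithfulness. The operator $\ad y\,\ad y'$ kills $V$, hence also $\g(1)$, and it kills $e,\tv,f$. Finally, if $w\in\fl$, then $[y,[y',w]]$ lies in $\fl$ and acts on $V$ as
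$$-\bar y\bar w\bar y'-\bar y'\bar w\bar y.$$
This operator maps $V$ into $U$ and kills $U$. Thus $[y,[y',w]]\in I(U)$.
\end{proof}

\begin{lemma}\label{parabolic}
The normalizer of an inner ideal is a parabolic subalgebra of $\g$.
\end{lemma}
\begin{proof}
Let $\fq$ be the normalizer of the inner ideal $I$, and set $\fu=[I,I^\perp]$. An element $z$ lies in $\fq$ if and only if $([z,I],I^\perp)=0$. Hence $\fq=\fu^\perp$. We also have
$$([I,\fu],\g)=(I^\perp,[I,[I,\g]])=0,$$
so $[I,\fu]=0$, and in particular $\fu\subseteq\fq$. Since $\fu$ is $\fq$-stable, it is a subalgebra. The Killing form vanishes on it, so it is solvable by Cartan's criterion. Let $\fb'$ be a Borel subalgebra containing $\fu$.

The space $\fu$ is spanned by the elements $[y,w]$ with $y\in I$ and $w\in I^\perp$. Such an element commutes with $y$. By Jacobson's lemma, a commutator of two complex matrices which commutes with one of them is nilpotent. So $[y,w]$ is a nilpotent element of $\fb'$. It follows that $\fu\subseteq[\fb',\fb']$, and $\fq\supseteq[\fb',\fb']^\perp=\fb'$.
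\end{proof}

Note that in the next statement $I$ is not assumed to be $\sigma$-stable.

\begin{prop}\label{graded}
Let $I$ be an abelian inner ideal of $\g$. Then $I\cap\gu=k\fm$ for some $k\in\Go$ and some $\bo$-stable abelian subalgebra $\fm\subseteq\gu$.
\end{prop}
\begin{proof}
The space $J=\bigcap_{j\in\Z}\sigma^j(I)$ is a $\sigma$-stable inner ideal. Every subspace of $\gu$ is $\sigma$-stable, so $J\cap\gu=I\cap\gu$. By Lemma \ref{parabolic}, the normalizer $\fq$ of $J$ is a $\sigma$-stable parabolic subalgebra. Let $\fu=\fq^\perp$ be its nilradical.

The subalgebra $\fu\cap\go$ consists of nilpotent elements of $\g$, so it is the Lie algebra of a unipotent subgroup of $\Go$. It is therefore contained in $[\fb',\fb']$ for some Borel subalgebra $\fb'$ of $\go$. Hence $\fb'$ is orthogonal to $\fu\cap\go$. It is also orthogonal to the other eigenspaces of $\sigma$ in $\fu$. Thus $\fb'\subseteq\fu^\perp=\fq$, and $\fb'$ normalizes $J\cap\gu$. It remains to choose $k\in\Go$ with $\fb'=k\bo$.
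\end{proof}

\section{The structure of an arbitrary abelian subalgebra}
We can now prove Theorem A, in a more precise form.

\begin{theorem}\label{inner}
For every abelian subalgebra $\fa\subseteq\g$ there is an abelian inner ideal $I$ of $\g$ such that $\fa\cap I$ has codimension at most $\hv-1$ in $\fa$. If $\fa\subseteq\gu$, then $\fa\cap I=\fa\cap k\fm$, with $k\in\Go$ and $\fm\subseteq\gu$ abelian and $\bo$-stable.
\end{theorem}
\begin{proof}
The second assertion follows from Proposition \ref{graded}. The first is invariant under conjugation by $G$, so we may assume $\fa\subseteq\fb$.

Let $\fa$ act on $\g$ by the adjoint action, and take $X=\OO$. The dense set $Bf$ contains a generic point. After conjugating $\fa$ by an element of $B$, we may assume that $f$ itself is generic. By Lemma \ref{isotropic}, the centralizer $\fa_f$ has codimension at most $\hv-1$ in $\fa$.

We claim that $\fa_f\subseteq\fl$. Let $y\in\fa_f$. Since $y\in\fb$, we have $[y,e]=ce$ for some $c\in\C$. Then
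$$c\,(e,f)=([y,e],f)=-(e,[y,f])=0,$$
so $c=0$. Thus $y$ centralizes both $e$ and $f$, as claimed.

It follows that $U=[\fa_f,V]$ is a subspace of $V$. Since $V\subseteq T=T_f\OO$, Lemma \ref{DV} gives $[\fa_f,U]=0$. Hence $\fa_f\subseteq I(U)$, and we conclude by Lemma \ref{IU}.
\end{proof}

\begin{rem}
The proof gives $\dim\fa\le\hv-1+\dim I(U)$. The summand $\hv-1$ is the one which appears in Suter's formula and, for symmetric spaces, in \cite[Section 7]{CMPP}. There it is the length of an element of the affine Weyl group. Here it is the dimension of a Lagrangian subspace of $T_f\OO$.
\end{rem}

We next discuss the constant. In the adjoint case, let $\delta(\g)$ be the smallest number which can replace $\hv-1$ in Theorem A. Recall that $\hv-1=n-3$ for $so_n$.

\begin{prop}\label{sharp}
If $\g$ is of type $A$ or $C$, then $\delta(\g)=\hv-1$. Moreover $\delta(so_n)\ge n-O(\sqrt n)$.
\end{prop}
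\begin{proof}
Abelian ideals of Borel subalgebras consist of nilpotent elements, so they meet a Cartan subalgebra trivially. In types $A$ and $C$ the rank equals $\hv-1$. This proves the first claim.

For the second, let $n$ be large, let $s$ be the least positive integer with $\binom s2\ge n-2s$, and set $m=n-2s$. Thus $s=O(\sqrt n)$. Choose in $\C^n$ a basis $u_1,\dots,u_s$ of an isotropic subspace, and orthonormal vectors $v_1,\dots,v_m$ orthogonal to this subspace. Let $p_1,\dots,p_m$ be distinct vectors of the form $u_a+u_b$ with $a<b$. Identify $\End(\C^n)$ with $\C^n\otimes\C^n$ by means of the bilinear form, and set
$$y_i=p_i\otimes v_i-v_i\otimes p_i\in so_n.$$
Then $y_iy_j=0$ for $i\ne j$, and $y_i^2=-p_i\otimes p_i$. So the $y_i$ span an abelian subalgebra $\fa$ of dimension $m$.

Suppose that $y=\sum c_iy_i\ne0$ lies in an abelian ideal of some Borel subalgebra. The orbit of such an element is spherical \cite{PR}, and a nilpotent element with a spherical orbit satisfies $(\ad y)^4=0$ \cite{Pan94}. Since $y^3=0$, on $so_n=\Lambda^2\C^n$ we have
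$$(\ad y)^4(w\wedge w')=6\,y^2w\wedge y^2w'.$$
So $y^2$ has rank at most one. Thus $\sum c_i^2\,p_i\otimes p_i=u\otimes u$ for some vector $u=\sum\lambda_au_a$. The off-diagonal entries of the left hand side, in the basis $(u_a)$, include all the numbers $c_i^2$. In particular $u\neq0$.

In the same matrix, each diagonal entry is the sum of the other entries of its row. Hence $2\lambda_a^2=\lambda_a\sum_b\lambda_b$ for all $a$. So every nonzero $\lambda_a$ equals $\frac12\sum_b\lambda_b$, and there are exactly two of them. Consequently only one $c_i$ is nonzero.

We conclude that $\fa$ meets every abelian ideal of every Borel subalgebra in dimension at most one. Therefore $\delta(so_n)\ge m-1$.
\end{proof}

As a first application we estimate the number of parameters on which abelian subalgebras depend. Let $\mathcal A_r$ be the projective variety of $r$-dimensional abelian subalgebras of $\gu$. Let $\alpha$ be the largest dimension of a $\bo$-stable abelian subalgebra of $\gu$. In the adjoint and symmetric cases $\alpha$ is given by the formulas of \cite[Section 7]{CMPP}.

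\begin{cor}\label{variety}
In the adjoint and symmetric cases, for $0\le r\le\alpha$ we have
$$0\le\dim\mathcal A_r-r(\alpha-r)\le(\hv-1)\dim\gu+\dim(\go/\bo).$$
\end{cor}
\begin{proof}
The variety $\mathcal A_r$ contains a Grassmannian of dimension $r(\alpha-r)$. For the upper bound set $c=\hv-1$ and $N=\dim\gu$. If $r\le c$, then $\dim\mathcal A_r\le cN$.

Let $r>c$. There are finitely many $\bo$-stable abelian subalgebras $\fm\subseteq\gu$ \cite{CMP,CMPP}. By Theorem A, every point of $\mathcal A_r$ is obtained by choosing a conjugate of one of them, then an $(r-c)$-dimensional subspace of this conjugate, and then an $r$-dimensional subspace of $\gu$ containing the latter. The first choice depends on at most $\dim(\go/\bo)$ parameters. The other two depend on at most
$$(r-c)(\alpha-r+c)+c(N-r)=r(\alpha-r)+c(N-\alpha+r-c)$$
parameters, and $N-\alpha+r-c\le N$.
\end{proof}

\begin{example}
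For $\gu=\g=sl_n$ we have $\alpha=\lfloor n^2/4\rfloor$, and the error term is $O(n^3)$. So $\max_r\dim\mathcal A_r=n^4/64+O(n^3)$.
\end{example}

\section{Horizontal submanifolds and Schubert cells}\label{horizontal}
In this section we prove Theorem B. All gradings are treated at once inside the affine Grassmannian.

\subsection{Flag varieties}
Set $\cO=\C[[t]]$ and $\cK=\C((t))$. For a vector space $E$ write $E(\cO)=E\otimes\cO$ and $E(\cK)=E\otimes\cK$. Let $\Gr=G(\cK)/G(\cO)$, with base point $o$. We use the following standard facts (see \cite{Zhu}).
\begin{enumerate}
\item $\Gr$ is an increasing union of $G(\cO)$-stable projective varieties. On each of them $G(\cO)$ acts through a quotient $G(\cO/t^j)$.
\item Let $G^-=\{\gamma\in G(\C[t^{-1}])\mid\gamma(\infty)=1\}$. The map $\gamma\mapsto\gamma o$ is an isomorphism of $G^-$ onto an open neighbourhood of $o$.
\item The affine Grassmannian of the reductive subgroup $L$ embeds in $\Gr$ as the closed subset $L(\cK)o$. In particular $L^-o$ is open in $L(\cK)o$, where $L^-=G^-\cap L(\cK)$.
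\end{enumerate}

The subspace $t^{-1}\g(\cO)/\g(\cO)$ of the tangent space at $o$ is $G(\cO)$-stable, so it defines an invariant distribution on $\Gr$. By a {\it horizontal submanifold} we mean a locally closed complex submanifold of one of the varieties in (1) which is tangent to this distribution. For instance, if $\fa$ is an abelian subalgebra consisting of nilpotent elements, then
$$C(\fa)=\exp(t^{-1}\fa)\,o$$
is a horizontal subvariety isomorphic to $\fa$.

Let $\tilde\sigma$ be the automorphism of $G(\cK)$ and of $\Gr$ obtained by combining $\sigma$ with $t\mapsto\zeta t$. Let $\cG$ be its fixed point group in $G(\cK)$, and set $\cX=\cG o$. Note that $\Go\subseteq\cG$, and that for $y\in\g$ the element $t^{-1}y$ is fixed exactly when $y\in\gu$.

\begin{rem}
In the adjoint case $\cX=\Gr$. In the symmetric case $\cG$ is a twisted loop group and $\cX$ is one of its partial flag varieties. In both cases a $\bo$-stable abelian subalgebra $\fm$ corresponds to an element $w$ of the affine Weyl group, in such a way that $t^{-1}\fm$ is the sum of the root spaces opposite to the inversions of $w$ \cite[Section 3]{CMPP}. Thus $C(\fm)$ is the translate by $w$ of the Schubert cell of $w^{-1}$.

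In the $\Z$-graded case $\cG$ is a copy of $G$, with Lie algebra $\bigoplus_jt^{-j}\g_j$. Then $\cX=G/P$, where $P$ has Lie algebra $\bigoplus_{j\le0}\g_j$, and the horizontal distribution is the one defined by $\g_1$. This is Griffiths transversality, and the $C(\fm)$ are translates of the open cells of the horizontal Schubert varieties of \cite{Ro}.
\end{rem}

The precise form of Theorem B is the following.

\begin{theorem}\label{cells}
Let $Z\subseteq\cX$ be a horizontal submanifold. Every point of a dense open subset of $Z$ lies on a submanifold $Z'\subseteq Z$ of codimension at most $\hv-1$ such that
$$Z'\subseteq\gamma\,C(\fm)$$
for some $\gamma\in\cG$ and some $\bo$-stable abelian subalgebra $\fm\subseteq\gu$.
\end{theorem}

\subsection{Construction of the leaves}
The orbit map $G\to\OO$ is smooth, so $G(\cO)$ acts transitively on the set $\OO(\cO)$ of arcs in $\OO$. By moving an arc $x$ to the constant arc $f$ we see that
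\begin{equation}\label{saturated}
[\g(\cK),x]\cap\g(\cO)=[\g(\cO),x]\qquad\text{for all }x\in\OO(\cO).
\end{equation}

\begin{lemma}\label{leaf}
Let $Z\subseteq\Gr$ be a horizontal submanifold of positive dimension. For every $z_0$ in a dense open subset of $Z$ there are a submanifold $Z'\ni z_0$ of codimension at most $\hv-1$, an element $\gamma_0\in G(\cK)$ with $\gamma_0o=z_0$, and an $\cO$-module $W$ with $T(\cO)\subseteq W\subseteq t^{-1}T(\cO)$, such that:
\begin{enumerate}
\item every $z\in Z'$ can be written as $z=\gamma_0\gamma o$, where $\gamma f=f$ and
$$tW\subseteq\gamma\,T(\cO)\subseteq W;$$
\item $tW$ contains an element of $\tv+\fn(\cO)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The statement is local and invariant under translation. So we may assume that $Z$ is connected and that $z=\phi(z)o$, with $\phi:Z\to G^-$ holomorphic. Choose $N\ge1$ such that all the operators $\phi(z)^{\pm1}$ on $\g(\cK)$ have poles of order at most $N$.

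Since $Z$ is horizontal, the form $\omega=\phi^{-1}d\phi$ takes values in $t^{-1}\g(\cO)$. Let $\rho$ be its coefficient of $t^{-1}$. It is injective on each tangent space. The coefficient of $t^{-2}$ in the equation $d\omega+\frac12[\omega,\omega]=0$ shows that $\rho(T_zZ)$ is an abelian subalgebra of $\g$.

Let $\OO'$ be the smooth irreducible variety of arcs in $\OO$ taken modulo $t^{2N}$. Consider the holomorphic map of finite dimensional manifolds
$$\pi:Z\times\OO'\longrightarrow t^{-N}\g(\cO)/t^N\g(\cO),\qquad(z,x)\mapsto\phi(z)x.$$
If $x$ is an arc, the image of $d\pi$ at $(z,x)$ is the reduction modulo $t^N\g(\cO)$ of
$$W(z,x)=\phi(z)\big([\g(\cO),x]+[\omega(T_zZ),x]\big).$$
Set $\Lambda(z,x)=\phi(z)[\g(\cO),x]$. Then
\begin{equation}\label{sandwich}
\Lambda(z,x)\subseteq W(z,x)\subseteq t^{-1}\Lambda(z,x).
\end{equation}
In particular $W(z,x)$ is an $\cO$-module.

The points $(z,x)$ at which $\pi$ has maximal rank and $(\rho(T_zZ),x(0))\ne0$ form a dense open subset of $Z\times\OO'$. Its projection to $Z$ is open and dense. Fix such a point $(z_0,x_0)$, lift $x_0$ to an arc, and set $X=\phi(z_0)x_0\in\g(\cK)$. By the constant rank theorem, near $(z_0,x_0)$ the map $\pi$ is a submersion onto a submanifold of its target. Let $\Phi$ be its fibre through $(z_0,x_0)$ in this neighbourhood. The image of $d\pi$ is the same at all points of $\Phi$.

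We now construct $Z'$. By Lemma \ref{isotropic}, the vectors $\xi\in T_{z_0}Z$ with $[\rho(\xi),x_0(0)]=0$ form a subspace of codimension at most $\hv-1$. For such a vector, $\eta=[\omega(\xi),x_0]$ has no pole. By \eqref{saturated} it lies in $[\g(\cO),x_0]$, so it defines a tangent vector to $\OO'$, and $(\xi,-\eta)\in\ker d\pi$. Thus the projection $\Phi\to Z$ has rank at least $\dim Z-\hv+1$ at $(z_0,x_0)$. Its image therefore contains a submanifold $Z'\ni z_0$ of codimension at most $\hv-1$.

Let $z\in Z'$. Then $X\equiv\phi(z)x$ modulo $t^N\g(\cO)$ for some arc $x$. Hence $x_z=\phi(z)^{-1}X$ lies in $\g(\cO)$. It satisfies the equations of $\overline\OO$, and each of its coefficients depends continuously on $z$. After shrinking $Z'$, we may assume that $x_z(0)\ne0$, so that $x_z\in\OO(\cO)$, and that $(z,x_z)\in\Phi$.

We claim that $W(z,x_z)$ does not depend on $z\in Z'$. It is contained in the fixed space $\mathcal T=[\g(\cK),X]$. By \eqref{saturated},
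$$W(z,x_z)\supseteq\Lambda(z,x_z)=\mathcal T\cap\phi(z)\g(\cO)\supseteq\mathcal T\cap t^N\g(\cO).$$
So $W(z,x_z)$ is determined by its reduction modulo $t^N\g(\cO)$. This reduction is the image of $d\pi$, which is constant along $\Phi$. The claim follows.

Choose $k_z\in G(\cO)$ with $k_zf=x_z$. Set
$$\gamma_0=\phi(z_0)k_{z_0},\qquad W=\gamma_0^{-1}W(z_0,x_0),\qquad\gamma=\gamma_0^{-1}\phi(z)k_z.$$
Then $z=\gamma_0\gamma o$, $\gamma f=f$ and $\gamma\,T(\cO)=\gamma_0^{-1}\Lambda(z,x_z)$. So (1) follows from \eqref{sandwich} and the claim. For $z=z_0$ we have $\gamma=1$, which gives $T(\cO)\subseteq W\subseteq t^{-1}T(\cO)$.

Finally, choose $\xi\in T_{z_0}Z$ with $(\rho(\xi),x_0(0))\ne0$. The element $w=[k_{z_0}^{-1}\omega(\xi),f]$ lies in $W$, and $(w,\tv)=2(\omega(\xi),x_0)$ has a simple pole. Hence the coefficient of $\tv$ in $tw\in T(\cO)$ is a unit of $\cO$. Dividing by this unit gives (2).
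\end{proof}

\subsection{Identification of the leaves}
We first forget about $\sigma$.

\begin{lemma}\label{incell}
In Lemma \ref{leaf}, after shrinking $Z'$ and multiplying $\gamma_0$ on the right by an element of $G(\cO)$, we have $Z'\subseteq\gamma_0\,C(I(U))$ for some subspace $U\subseteq V$.
\end{lemma}
\begin{proof}
The group $\exp\fn(\cO)$ fixes $o$ and $f$, preserves $T(\cO)$, and acts transitively on $\tv+\fn(\cO)$. Using it to modify $\gamma_0$ and $W$, we may assume by (2) that $\tv\in tW$.

Let $z=\gamma_0\gamma o$ be as in (1). Then $\gamma^{-1}\tv\in T(\cO)$. Since $[\gamma^{-1}\tv,f]=-2f$, we even have $\gamma^{-1}\tv\in\tv+\fn(\cO)$. After multiplying $\gamma$ on the right by an element of $\exp\fn(\cO)$, we may assume that $\gamma$ fixes $\tv$ as well as $f$. That is, $\gamma\in L(\cK)$.

The projection of $T=\C\tv\oplus V\oplus\C f$ onto $V$ commutes with $L$. It maps $W$ onto $V(\cO)+t^{-1}U$, for some subspace $U\subseteq V$ which does not depend on $z$. So (1) gives
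\begin{equation}\label{two}
U\subseteq\gamma\,V(\cO)\subseteq V(\cO)+t^{-1}U.
\end{equation}
These inclusions depend only on the coset $\gamma L(\cO)$. If $z$ is close to $z_0$, we may therefore take $\gamma\in L^-$.

Write the action of $\gamma$ on $V$ as $1+\sum_{j\ge1}t^{-j}\psi_j$. The second inclusion in \eqref{two} shows that $\psi_j=0$ for $j\ge2$ and that $\psi_1V\subseteq U$. For $u\in U$, the element $\gamma^{-1}u-u$ lies in $t^{-1}V[t^{-1}]$, and by the first inclusion it also lies in $V(\cO)$. So it is zero, and $\psi_1U=0$.

Let $y\in\fl$ be the derivative of $\gamma$ with respect to $t^{-1}$ at $t^{-1}=0$. It acts on $V$ as $\psi_1$, so $y\in I(U)$. The elements $\gamma$ and $\exp(t^{-1}y)$ of $L^-$ both act on $V$ as $1+t^{-1}\psi_1$. Since $L$ acts on $V$ with finite kernel, they are equal. Hence $z\in\gamma_0\,C(I(U))$.
\end{proof}

\begin{lemma}\label{congruence}
Let $I$ be an abelian inner ideal and $k\in G(\cO)$. Then $k\,C(I)$ and $C(k(0)I)$ coincide in a neighbourhood of $o$.
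\end{lemma}
\begin{proof}
We have $k(0)C(I)=C(k(0)I)$, so it suffices to treat the case $k(0)=1$. For $y\in I$, $w\in\g$ and $j\ge1$,
$$\exp(-t^{-1}\ad y)(t^jw)=t^jw-t^{j-1}[y,w]+\tfrac12t^{j-2}[y,[y,w]]\in\g(\cO)+t^{-1}I.$$
Thus the vector fields coming from $t\g(\cO)$ are tangent to $C(I)$ at each of its points. The kernel of $G(\cO)\to G$ acts through a connected algebraic group, so it preserves the closure of $C(I)$. It also fixes $o$. Hence $C(I)$ and $k\,C(I)$ are both open neighbourhoods of $o$ in this closure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cells}]
We may assume $\dim Z>0$. Let $z_0$, $Z'$ and $\gamma_0$ be as in Lemma \ref{incell}. Write $z_0=\gamma_1o$ with $\gamma_1\in\cG$. Then $\gamma_1^{-1}\gamma_0\in G(\cO)$. By Lemma \ref{congruence}, after shrinking $Z'$ we have $\gamma_1^{-1}Z'\subseteq C(I)$ for some abelian inner ideal $I$.

The points of $\gamma_1^{-1}Z'\subseteq\cX$ are fixed by $\tilde\sigma$. Since $G^-\to\Gr$ is injective, a point $\exp(t^{-1}y)o$ with $y\in I$ is fixed only if $y\in\gu$. Hence $\gamma_1^{-1}Z'\subseteq C(I\cap\gu)$. By Proposition \ref{graded}, $C(I\cap\gu)=k\,C(\fm)$ with $k\in\Go$ and $\fm$ abelian and $\bo$-stable. Take $\gamma=\gamma_1k$.
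\end{proof}

\section{Commuting matrices and dimension bounds}
In this section we prove Theorem C. The dimension of the algebra generated by given matrices does not change under field extensions. So we work over an algebraically closed field $\F$, of any characteristic.

Let $A\subseteq\End(E)$ be a commutative unital subalgebra, and let $v\in E$ be generic. Apply Lemma \ref{DV} with $X=E$. It says that the annihilator of $v$ in $A$ lies in the Schur block $\Hom(E/Av,Av)$. This is the associative form of Theorem A. In particular
\begin{equation}\label{square}
(\Ann_Av)^2=0.
\end{equation}
To make use of \eqref{square} we need to control the square of an ideal.

\begin{lemma}\label{colength}
If $K$ is an ideal of finite codimension in $R=\F[t_1,\dots,t_m]$, then $\dim R/K^2\le2^m\dim R/K$.
\end{lemma}
\begin{proof}
Fix a monomial order. The codimension of an ideal is the number of its standard monomials, that is, of the monomials which are not the leading monomial of any of its elements. Let $t^a$, with $a\in\mathbb N^m$, be standard for $K^2$, and set $b_i=\lfloor a_i/2\rfloor$. If $t^b$ were the leading monomial of some $p\in K$, then $t^a$ would be the leading monomial of $t^{a-2b}p^2\in K^2$. So $t^b$ is standard for $K$. The fibres of the map $a\mapsto b$ have $2^m$ elements.
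\end{proof}

Together, \eqref{square} and Lemma \ref{colength} already give the constant $2^d$. To reach the optimal constant we treat one of the matrices separately.

\begin{theorem}\label{matrices}
Let $A\subseteq\End(E)$ be the unital algebra generated by $d\ge1$ commuting operators. Then there is $v\in E$ with
$$\dim A\le2^{d-1}\dim Av.$$
For each $d$, the constant $2^{d-1}$ cannot be lowered.
\end{theorem}
\begin{proof}
Decompose $E$ into joint generalized eigenspaces $E_\chi$. The algebra $A$ is the product of its images $A_\chi$ in the $\End(E_\chi)$, and $A(\sum v_\chi)=\bigoplus A_\chi v_\chi$ for $v_\chi\in E_\chi$. So we may assume that there is only one $E_\chi$. After subtracting scalars, we may assume that the generators are nilpotent.

Regard $E$ as a module over $S=\F[t_1,\dots,t_d]$, and write $t=t_d$. Only finitely many of the submodules $E_j=t^jE$, $j\ge0$, are nonzero, and the maps $t^j:E\to E_j$ are surjective. We can therefore choose $v\in E$ such that, for every $j$, the vector $t^jv$ is generic in $E_j$ for the image of $S$ in $\End(E_j)$. Set
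$$P_j=\Ann_SE_j,\qquad K_j=\Ann_S(t^jv).$$
By \eqref{square}, applied to $E_j$, we have $K_j^2\subseteq P_j$.

There are isomorphisms of $S$-modules $t^jA\cong S/P_j$ and $t^jAv\cong S/K_j$. Hence
$$t^jA/t^{j+1}A\cong S/(P_j+tS),\qquad t^jAv/t^{j+1}Av\cong S/(K_j+tS).$$
Apply Lemma \ref{colength} to the image of $K_j$ in $S/tS=\F[t_1,\dots,t_{d-1}]$. We obtain
$$\dim t^jA/t^{j+1}A\le\dim S/(K_j^2+tS)\le2^{d-1}\dim t^jAv/t^{j+1}Av.$$
Summing over $j$ gives the inequality.

To see that the constant is optimal, let $M=(t_1,\dots,t_d)$ and $D(s)=\dim S/M^s=\binom{s+d-1}d$. The algebra $A=S/M^{2s}$ acts faithfully on its dual space $E=A^*$. For $v\in E$, the dimension of $Av$ is the rank of the bilinear form $(p,q)\mapsto v(pq)$ on $A$. This form vanishes identically on the image of $M^s$, which has codimension $D(s)$. So $\dim Av\le2D(s)$ for all $v$. On the other hand $\dim A=D(2s)$, and $D(2s)/(2D(s))$ tends to $2^{d-1}$ as $s\to\infty$.
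\end{proof}

This proves Theorem C. For $d=1$ it is the familiar fact that the degree of the minimal polynomial is the largest dimension of a cyclic subspace.

Let $f(n,d)$ be the largest dimension of a unital algebra generated by $d$ commuting $n\times n$ matrices. It equals $n$ for $d\le2$, and it equals Schur's number $\lfloor n^2/4\rfloor+1$ when $d$ is large enough. We can now locate the passage from linear to quadratic growth: it takes place when $d$ has order $\log n$.

\begin{cor}\label{growth}\
\begin{enumerate}
\item For every $d\ge1$ we have
$$(5/4)^{\lfloor d/4\rfloor}\le\sup_n\frac{f(n,d)}n\le2^{d-1}.$$
\item Let $0<\varepsilon<1$. If $f(n,d)\ge n^{1+\varepsilon}$, then $d>\varepsilon\log_2n$. Conversely, there is a constant $c_\varepsilon$ such that, for infinitely many $n$, we have $f(n,d)\ge n^{1+\varepsilon}$ for some $d\le c_\varepsilon\log n$.
\end{enumerate}
\end{cor}
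\begin{proof}
The upper bound in (1) and the first claim in (2) follow from Theorem C. For the other claims, take Schur's algebra in $gl_{2r}$, spanned by the identity and an off-diagonal $r\times r$ block. Its $j$-th tensor power has $jr^2$ generators and dimension $(r^2+1)^j$, and it acts faithfully in dimension $n=(2r)^j$. For (1) take $r=2$. For (2) fix $r$ with $r^2+1\ge(2r)^{1+\varepsilon}$.
\end{proof}

\end{document}
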